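\documentclass[11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\SP}{\mathbb{S}^{d-1}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cut}{\operatorname{cut}}

\begin{document}

\title{Entropic demixing of hard convex colloids and hard rods\\ in the continuum}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study a mixture of two species of freely rotating hard convex bodies in $\R^d$, $d\geq 3$: small colloids of an arbitrary convex shape, for example spheres, and long thin rods. The only interaction is that no two bodies may overlap, so the mixture is additive. We prove that it demixes. For every reduced rod activity above the mean-field critical value $e$, and for all sufficiently extreme but fixed size ratios, the pressure is not differentiable in the activity of the colloids. At the transition a colloid-rich and a rod-rich Gibbs state coexist. Both are dilute and locally close to a homogeneous isotropic fluid, and we determine their densities asymptotically. Our main tools are a continuity estimate for the partition function with respect to the cut norm of the Mayer function, and an entropy inequality which bounds the partition function of an arbitrary region up to a small surface term. They replace the cluster expansions of Pirogov--Sinai theory.

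\medskip
\noindent\textbf{Keywords} Demixing transition $\cdot$ Additive hard-core mixture $\cdot$ Rod--sphere mixture $\cdot$ Second virial functional $\cdot$ Continuum Gibbs measure $\cdot$ Peierls argument
\end{abstract}

\section{Introduction}\label{sec:intro}

A mixture of hard particles has no energy scale, so it can only separate into two phases for reasons of entropy. Such a mixture is called additive if each particle is a rigid body and a configuration is admissible exactly when the bodies are disjoint. Whether an additive mixture can separate into two fluids is a classical question in the theory of liquids \cite{LR,BH,FL}. We consider it for the standard model of colloids immersed in a suspension of rods.

Let $d\geq3$, let $\mathbb{B}$ be the closed unit ball, and let $\K\subset\mathbb{B}$ be a compact convex set with non-empty interior. A \emph{colloid} $(x,R)\in\R^d\times SO(d)$ occupies the set $x+aR\K$. A \emph{rod} $(y,p)\in\R^d\times\SP$ occupies the spherocylinder $y+[-\frac12,\frac12]p+b\mathbb{B}$. We write $u$ for a particle of either species, and $du$ for Lebesgue measure in the position times the uniform probability measure in the orientation. Let $f(u,u')=1$ if the two bodies intersect and $f(u,u')=0$ otherwise. We denote by $1/N$ the mean excluded volume of a colloid and a rod, that is, the integral of $f(u,\cdot)$ over all particles of the species opposite to $u$. In the regime considered below, $N$ is of order $a^{1-d}$.

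The activity of a particle $u$ is $Nz_s(u)$, where
\[
z_s=ze^{s}\ \text{ for colloids},\qquad z_s=z\ \text{ for rods}.
\]
On finite configurations $\omega$ in a bounded region we use the measure $\lambda_s$ and the hard-core factor $\Theta$ given by
\[
\int F\,d\lambda_s=\sum_{n\geq0}\frac{1}{n!}\int F(\{u_1,\dots,u_n\})\prod_{i=1}^nNz_s(u_i)\,du_i,
\qquad
\Theta(\omega)=\prod_{\{u,u'\}\subset\omega}\bigl(1-f(u,u')\bigr).
\]
For the torus $\T=\R^d/M\Z^d$ we put
\[
Z_M(s)=\int\Theta\,d\lambda_s,\qquad P_M(s)=\frac{\ln Z_M(s)}{NM^d},\qquad P(s)=\lim_{M\to\infty}P_M(s).
\]
The interaction is repulsive and has finite range, so the limit exists and agrees with the one for free boundary conditions \cite{RuelleBook}. The pressure $P$ is convex, and $NP'$ is the number density of the colloids.

For two species of hard spheres, Lebowitz and Rowlinson \cite{LR} found no demixing within the Percus--Yevick approximation. Biben and Hansen \cite{BH} reached the opposite conclusion with a different closure, and later simulations \cite{DRE} indicated that this transition is pre-empted by freezing. Frenkel and Louis \cite{FL} gave an exactly solvable hard-core mixture on a lattice which does demix. For spheres and thin rods in the continuum, a fluid--fluid transition was observed in simulations by Bolhuis and Frenkel \cite{BF}, and it is predicted by free-volume and density functional theories \cite{VL,Schmidt}.

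The classical rigorous results in the continuum concern non-additive mixtures. In the Widom--Rowlinson model \cite{WR} unlike particles exclude each other while like particles overlap freely. Ruelle \cite{Ruelle} proved that it demixes, Lebowitz and Lieb \cite{LL} allowed a small hard core between like particles, and Georgii and H\"aggstr\"om \cite{GH} treated a large class of symmetric models. Bricmont, Kuroda and Lebowitz \cite{BKL} dealt with non-symmetric Widom--Rowlinson models at high activity. For mixtures of rigid bodies, convergent expansions are available at low density \cite{JKT}. However, we are not aware of a published proof of fluid--fluid demixing in an additive mixture of convex bodies in the continuum.

In order to state our result, let $z>e$. By Lemma \ref{lem:min} below there is exactly one pair $n_+>n_->0$ with
\begin{equation}\label{eq:npm}
n_+=ze^{-n_-},\qquad n_-=ze^{-n_+}.
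\end{equation}
Let $\rho^\pm$ be the function which equals $n_\pm$ on colloids and $n_\mp$ on rods.

\begin{theorem}[Demixing of colloids and rods]\label{thm:main}
Let $d\geq3$, let $\K$ be as above, and let $z>e$ and $\delta>0$. There is $\varepsilon_0>0$ such that whenever
\begin{equation}\label{eq:thin}
0<a\leq\varepsilon_0,\qquad b\geq0,\qquad b^{d-2}\leq\varepsilon_0\,a^{d-1},
\end{equation}
there is $s_\star\in[-\delta,\delta]$ with the following properties.
\begin{enumerate}
\item[(a)] The pressure is not differentiable at $s_\star$, and
\[
P'(s_\star-)\leq n_-+\delta,\qquad P'(s_\star+)\geq n_+-\delta.
\]
\item[(b)] At $s=s_\star$ there are two distinct infinite-volume Gibbs measures $\mu^+$ and $\mu^-$, both invariant under translations and rotations, such that
\begin{equation}\label{eq:fluid}
\int\Bigl|\frac1N\sum_{u\in\omega}g(u)-\int g\rho^\pm\,du\Bigr|^2\,d\mu^\pm(\omega)\leq\delta
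\end{equation}
for every measurable $g$ with $|g|\leq1$ which vanishes on all particles located outside some ball of diameter one.
\end{enumerate}
\end{theorem}

The sizes $a$ and $b$ stay fixed in the thermodynamic limit. For $d=3$, $\K=\mathbb{B}$ and $b=0$ the model is that of \cite{BF}. In both phases the bodies fill only a fraction $O(a)$ of space. Since no regularity of $g$ is required, \eqref{eq:fluid} bounds orientational order and density modulations of every wavelength. It is in this sense that we call the two phases fluids.

The proof has two main steps. First we show that the logarithm of the partition function changes little if $f$ is modified by a kernel which is small in the cut norm, even if it is not small in $L^1$. This allows us to replace the hard cores by a mean-field interaction wherever we wish to cut or glue the system. Secondly, we show that the existence of one nearly pure state on the torus bounds the partition function of that phase in \emph{every} region, with a small surface error. A Peierls argument then shows that the colloid-rich and the rod-rich state must occur at the same activity.

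\begin{rem}
The closest earlier works are \cite{BKL} and the proof of a liquid--vapour transition for Kac potentials by Lebowitz, Mazel and Presutti \cite{LMP}. We summarise what we take from the literature and what is different.
\begin{itemize}
\item Contours defined through a coarse-grained density, whose cost is computed from a mean-field functional, are taken from \cite{LMP}. There each particle interacts weakly with many others. Here the interaction is a hard core, and an excluded volume corresponds to a bounded number of particles.
\item Treating large and small contours differently, and weighing the large ones against a loss in volume, goes back to Pirogov and Sinai \cite{PS} and Zahradn\'ik \cite{Z}. In contrast to these works and to \cite{BKL,LMP}, we use no cluster expansion and no decay of correlations within a phase.
\item The cut norm is due to Frieze and Kannan \cite{FK}, and the continuity of free energies with respect to it is known for spin systems on dense graphs \cite{BCLSV}. Lemma \ref{lem:interp} is a counterpart for repulsive gases.
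\item Section \ref{sec:region} refines the proof of Shearer's inequality \cite{CGFS}. It uses the chain rule in a random order, a device which goes back at least to Kieffer \cite{Kieffer}.
\end{itemize}
\end{rem}

The paper is organised as follows. In Section \ref{sec:mf} we analyse the second virial functional of the mixture, and in Section \ref{sec:compare} we compare it with the particle system. In Section \ref{sec:pure} we construct two nearly pure states on the torus. They are used in Section \ref{sec:region} to bound the partition function of an arbitrary region. Section \ref{sec:peierls} contains the Peierls argument and the proof of Theorem \ref{thm:main}, and Section \ref{sec:conclusion} lists what remains open. Two technical lemmas are proved in the appendices.

\section{The second virial functional and the cost of leaving its minimisers}\label{sec:mf}

Throughout, $C$ and $c$ denote positive constants which depend only on $d$, $\K$ and $z$, while $C_\zeta$ may also depend on $\zeta$. We will choose, in this order, a small accuracy $\zeta$, a large length $\ell\in4\mathbb{N}$, a small number $\eta\leq\zeta$, a partition $\mathcal{P}$, and finally $\varepsilon_0$. None of them depends on $M$, which is a large multiple of $\ell$. Decreasing $\varepsilon_0$ makes $N$ as large as we please. We put $L=e^2z$ and always assume that $|s|\leq\eta\leq1$, so that $z_s\leq L/e$.

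A \emph{cube} is a unit lattice cube of $\T$, and a \emph{region} $\Lambda$ is a union of $|\Lambda|$ cubes. Two cubes are \emph{near} if their centres differ by at most $2$ in each coordinate. Thus overlapping particles are located in near cubes. We denote by $\partial\Lambda$ the union of the cubes of $\Lambda$ which are near a cube of $\Lambda^c$. The symbol $\int_\Lambda$ means integration with respect to $du$ over the particles of both species located in $\Lambda$.

\subsection{Homogeneous states}

In the second virial approximation \cite{Onsager}, and with the excluded volume of like particles neglected, the free energy of a homogeneous isotropic state with densities $N\alpha$ and $N\beta$ is $N$ times
\[
S(\alpha)+S(\beta)+\alpha\beta,\qquad\text{where } S(\alpha)=\alpha\ln(\alpha/z)-\alpha .
\]
This is the mean-field free energy of \cite{WR}. We include the following known fact for completeness.

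\begin{lem}\label{lem:min}
For $z>e$ the system \eqref{eq:npm} has exactly one solution with $n_+>n_-$. If
\begin{equation}\label{eq:P0}
P_0:=-S(n_+)-S(n_-)-n_+n_-,\qquad \Phi(\alpha,\beta):=S(\alpha)+S(\beta)+\alpha\beta+P_0,
\end{equation}
then $\Phi\geq0$ on $[0,\infty)^2$, and $\Phi$ vanishes only at $(n_+,n_-)$ and $(n_-,n_+)$.
\end{lem}

\begin{proof}
The free energy is coercive and $S'(0+)=-\infty$. Hence minimisers exist, are interior, and satisfy $\alpha=ze^{-\beta}$, $\beta=ze^{-\alpha}$. A solution with $\alpha=\beta$ has $\alpha>1$ and Hessian determinant $\alpha^{-2}-1<0$, so it is not a minimiser. If $t=\alpha-\beta>0$, then $\alpha/\beta=e^t$, and therefore
\[
\alpha=\frac{t}{1-e^{-t}},\qquad\beta=\frac{t}{e^t-1}<1,\qquad\alpha\beta=\frac{(t/2)^2}{\sinh^2(t/2)}<1 .
\]
Along this curve $\alpha'>0$ and $\alpha e^{-\alpha}=\beta e^{-\beta}$. It follows that $\ln z=\ln\alpha+\beta$ has derivative $\frac{\alpha'(1-\alpha\beta)}{\alpha(1-\beta)}>0$. Hence $z$ determines $t$.
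\end{proof}

\subsection{Inhomogeneous states}

Let $A(R,p)$ be the $(d-1)$-volume of the projection of $R\K$ onto $p^\perp$, divided by its mean value. It is continuous and positive, and it has mean one in each variable separately. A \emph{bond} is a pair $(u,u')$ consisting of a colloid $u$ located on the axis of a rod $u'$. We equip the bonds with the measure
\[
\int F\,dB=\int dy\,dp\,dR\int_{-1/2}^{1/2}dt\;A(R,p)\,F\bigl((y+tp,R),(y,p)\bigr).
\]
Both marginals of $B$ are equal to $du$. We define a symmetric, positivity preserving operator $J$ with $J1=1$ by
\[
\langle g,Jg'\rangle=\int\bigl(g(u)g'(u')+g'(u)g(u')\bigr)\,dB .
\]
By \eqref{eq:npm} we have $\rho^\pm=ze^{-J\rho^\pm}$. Let $B(\Lambda,\Lambda')$ be the measure of the bonds with colloid in $\Lambda$ and rod in $\Lambda'$. Integrating over $R$ and substituting $(y,t)\mapsto(y+tp,-t)$ gives
\begin{equation}\label{eq:sym}
B(\Lambda,\Lambda')=B(\Lambda',\Lambda).
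\end{equation}
We write $\cut(\Lambda)=B(\Lambda,\Lambda^c)$. For a density $\rho\geq0$ we put $\hat\rho=\min(\rho,L)$ and define its excess free energy in $\Lambda$ by
\[
\En_\Lambda(\rho)=\int_{u,u'\text{ in }\Lambda}\Phi\bigl(\hat\rho(u),\hat\rho(u')\bigr)\,dB+\int_\Lambda(\rho-L)_+ .
\]

We divide $\T$ into \emph{cells} of side $\ell$. For a cell $D$, let $D'$ and $D''$ be obtained by moving each face outwards by $\ell/4$ and $\ell/2$, respectively. Given $\rho$, we say that $D$ has \emph{phase} $q\in\{+,-\}$ if
\[
\int_{D'}|\rho-\rho^q|\leq\zeta\ell^d,
\]
and that it is a \emph{defect} if it has neither phase. Two cells are \emph{adjacent} if their closures meet. In that case their enlargements share a volume of at least $(\ell/2)^d$. We assume that $\zeta<2^{-d}(n_+-n_-)$. Then the phase of a cell is unique, and adjacent cells never have opposite phases.

The important feature of the next lemma is that the exponent of $\zeta$ is smaller than one. All surface errors below will be linear in $\zeta$.

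\begin{lem}\label{lem:defect}
There is $c_0=c_0(d,\K,z)>0$ such that, if $\ell$ is sufficiently large depending on $\zeta$, every defect $D$ satisfies
\[
\En_{D''}(\rho)\geq c_0\,\zeta^{1-1/d}\ell^{d-1}.
\]
\end{lem}

\begin{proof}
Put $E=\En_{D''}(\rho)$ and $\bar n=(n_++n_-)/2$. Let $Q$ be obtained by moving each face of $D'$ outwards by one. For $\ell\geq8$, the bonds whose colloid is in $Q$ lie in $D''$, and they include all bonds with an end in $D'$.

Let $\chi=\one\{\hat\rho>\bar n\}$ on colloids and $\chi=\one\{\hat\rho<\bar n\}$ on rods. By Lemma \ref{lem:min} we have $\Phi\geq c|\chi(u)-\chi(u')|$ on every bond. We compare two colloids at $x=y+tp$ and $x'=y+t'p$ through the rod $(y,p)$. The image of $dy\,dp\,dt\,dt'$ under this map has a density proportional to $(1-|x-x'|)_+|x-x'|^{1-d}$. Since $A\geq c$, we obtain
\begin{equation}\label{eq:nonlocal}
\int_{x,x'\in Q,\ |x-x'|\leq1/2}|\chi(x,R)-\chi(x',R')|\,dx\,dR\,dx'\,dR'\leq CE .
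\end{equation}
Divide $Q$ into small cubes of side $1/(4d)$. Let $V$ be the union of those in which the mean $m$ of $\chi$ over colloids exceeds $1/2$. A single small cube contributes at least $c\min(m,1-m)$ to \eqref{eq:nonlocal}. Two small cubes with a common face, exactly one of which lies in $V$, contribute at least $c$. Hence $\chi=\one_V$ outside a set of colloids of measure at most $CE$, and the perimeter of $V$ in $Q$ is at most $CE$.

The relative isoperimetric inequality in a cube, which is scale invariant, gives $\min(|V|,|Q\setminus V|)\leq CE^{d/(d-1)}$. So there is $q$ such that $\hat\rho$ lies on the same side of $\bar n$ as $n_q$ for all colloids in $Q$, apart from a set of measure at most $C(E+E^{d/(d-1)})$. If $(\alpha,\beta)\in[0,L]^2$ and $(\alpha-\bar n)(n_q-\bar n)\geq0$, then Lemma \ref{lem:min} and compactness give
\[
|\alpha-n_q|+|\beta-n_{-q}|\leq2^{-d-1}\zeta+C_\zeta\Phi(\alpha,\beta).
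\]
We integrate over the bonds whose colloid is in $Q$, using the bound $2L$ on the exceptional set, and add $\int_{D'}(\rho-L)_+$. As $|Q|\leq(2\ell)^d$, this yields
\[
\zeta\ell^d<\int_{D'}|\rho-\rho^q|\leq\tfrac12\zeta\ell^d+C_\zeta E+CE^{d/(d-1)} .
\]
If $E<c_0\zeta^{1-1/d}\ell^{d-1}$, with $c_0$ small and $\ell$ large, each of the last two terms is at most $\zeta\ell^d/4$. This is a contradiction.
\end{proof}

\section{Comparison of the hard-core mixture with the second virial functional}\label{sec:compare}

In this section we show that the hard cores can be replaced by a mean-field interaction in any part of the torus, at a price proportional to the volume of that part. We then use this to cut the torus into three pieces.

\subsection{Continuity with respect to the cut norm}

Let $\mathcal{P}$ be a finite partition of the particles located in $[0,1)^d$ into \emph{atoms} $I$ of measure $|I|>0$, each containing particles of one species only. We repeat it periodically and denote by $\Pi$ the operator which averages over atoms. If $\omega$ has $n_I$ particles in $I$, its \emph{profile} $\rho_\omega$ is the function equal to $n_I/(N|I|)$ on $I$. The operator $\bar J=\Pi J\Pi$ has a bounded kernel which vanishes for like particles. Hence the Mayer function $\bar f=1-e^{-\bar J/N}$ satisfies
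\begin{equation}\label{eq:soft}
\prod_{\{u,u'\}\subset\omega}\bigl(1-\bar f(u,u')\bigr)=\exp\Bigl(-N\int\rho_\omega(u)\rho_\omega(u')\,dB\Bigr).
\end{equation}
The same identity holds if both sides are restricted to a given family of unordered pairs of cubes. We identify kernels with the corresponding integral operators.

\begin{lem}\label{lem:approx}
Given $\eta$, one can choose $\mathcal{P}$ and then $\varepsilon_0$ such that \eqref{eq:thin} implies $N\int f(u,u')\,du'\leq2$ for all $u$, and
\[
|\langle g,(Nf-J)g'\rangle|+|\langle g,(J-\bar J)g'\rangle|+|\langle g,(\bar J-N\bar f)g'\rangle|\leq\eta^2
\]
for all measurable $g,g'$ with $|g|,|g'|\leq1$, each supported in a single cube.
\end{lem}

The proof is given in Appendix \ref{app:approx}. We call $w(\omega)=\prod_Iw_I(n_I)$ an \emph{admissible weight} if $w_I(0)>0$ and $0\leq w_I(n+1)\leq e^{L+3}w_I(n)$ for all $I$ and $n$.

\begin{lem}\label{lem:interp}
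Let $w$ be an admissible weight, and let $\lambda$ be defined like $\lambda_s$ with any activity $N\tilde z(u)\leq NL$. If $f$ is replaced by $\bar f$ on $k$ unordered pairs of near (possibly equal) cubes, then $\ln\int w\,\Theta\,d\lambda$ changes by at most $C\eta^2Nk$.
\end{lem}

\begin{proof}
Let $f_t$, $0\leq t\leq1$, be the linear interpolation between the two Mayer functions. Let $Z_t$ be the corresponding weighted partition function and $\E_t$ the expectation. For $w(\omega)>0$ put
\[
\pi(u)=\tilde z(u)\,\frac{w(\omega\cup u)}{w(\omega)}\prod_{v\in\omega}\bigl(1-f_t(u,v)\bigr),\qquad\text{so that } 0\leq\pi\leq C .
\]
Differentiating the product over pairs, we obtain
\[
\frac{d}{dt}\ln Z_t=-\frac{N^2}{2}\,\E_t\iint(f_1-f_0)(u,u')\,\pi_2(u,u')\,du\,du',
\]
where
\[
\pi_2(u,u')=\tilde z(u)\tilde z(u')\frac{w(\omega\cup\{u,u'\})}{w(\omega)}\prod_{v\in\omega}\bigl(1-f_t(u,v)\bigr)\bigl(1-f_t(u',v)\bigr)\leq C .
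\]
Configurations with $w(\omega)=0$ do not contribute, because their weight remains zero when particles are added.

Unlike particles lie in different atoms, so for them $\pi_2(u,u')=\pi(u)\pi(u')$. Lemma \ref{lem:approx}, applied for each fixed $\omega$, bounds their contribution by $C\eta^2N$ per pair of cubes. For like particles $J$ and $\bar f$ vanish. Taking indicator functions in Lemma \ref{lem:approx} shows that $N\iint f\leq\eta^2$ for each species and each pair of cubes. Their contribution therefore satisfies the same bound.
\end{proof}

\subsection{Cutting the torus}

For a region $\Lambda$ and $q\in\{+,-\}$ we define the partition function of the phase $q$ by
\begin{equation}\label{eq:W}
W^q_s(\Lambda)=e^{-Nn_+n_-\cut(\Lambda)}\int\exp\Bigl(-NL\int_{\partial\Lambda}(\rho_\omega-\rho^q)_+\Bigr)\Theta(\omega)\,d\lambda_s(\omega),
\end{equation}
where the integral runs over configurations in $\Lambda$. The prefactor accounts for half of the mean-field interaction across the boundary.

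\begin{prop}\label{prop:cut}
Let $\T$ be the disjoint union of regions $\Lambda_0,\Lambda_+,\Lambda_-$, where no cube of $\Lambda_+$ is near a cube of $\Lambda_-$. Let $\lambda$ have the parameters $s,s_+,s_-\in[-\eta,\eta]$ in these regions, and put
\[
\Delta(\omega)=\int_{\partial\Lambda_+}|\rho_\omega-\rho^+|+\int_{\partial\Lambda_-}|\rho_\omega-\rho^-| .
\]
Then
\[
\int\exp\Bigl(\frac N2\En_{\Lambda_0}(\rho_\omega)-NL\Delta(\omega)\Bigr)\Theta\,d\lambda
\leq W^+_{s_+}(\Lambda_+)\,W^-_{s_-}(\Lambda_-)\,e^{N(P_0+C\eta^2+L|s|)|\Lambda_0|}.
\]
\end{prop}

\begin{proof}
We first fix the profile $\rho$ in $\Lambda_0$, with occupation numbers $k_I$. For atoms in $\Lambda_0$ let
\[
w_I(n)=(\hat\rho/z_s)^{\,n-k_I}\exp\bigl(-L(N|I|\hat\rho-n)_+\bigr),\qquad\text{with }0^0=1 .
\]
Let $w$ be the product of these factors and $e^{-NL\Delta}$. This weight is admissible and $w_I(k_I)=1$, so
\[
Y(\rho):=\int\one\{\rho_\omega=\rho\text{ in }\Lambda_0\}\,e^{-NL\Delta}\,\Theta\,d\lambda\leq\int w\,\Theta\,d\lambda .
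\]
By Lemma \ref{lem:interp} we may replace $f$ by $\bar f$ for all pairs with at least one particle in $\Lambda_0$, at the price of a factor $e^{C\eta^2N|\Lambda_0|}$. These pairs now interact through \eqref{eq:soft}, restricted to the set $\mathcal{B}$ of bonds with at least one end in $\Lambda_0$.

Let $\tilde\rho$ be equal to $\hat\rho$ in $\Lambda_0$ and to $\rho^\pm$ in $\Lambda_\pm$. Since $0\leq\tilde\rho\leq L$,
\[
\rho_\omega(u)\rho_\omega(u')\geq\tilde\rho(u)\tilde\rho(u')-L(\tilde\rho-\rho_\omega)_+(u)-L(\tilde\rho-\rho_\omega)_+(u').
\]
After integration over $\mathcal{B}$, the last two terms are cancelled by the exponential factors in $w$. What is left of $e^{-NL\Delta}$ is the boundary weight in \eqref{eq:W}, and the integral over $\omega$ factorises over the three regions. An atom in $\Lambda_0$ contributes
\[
(\hat\rho/z_s)^{-k_I}e^{N|I|\hat\rho}\leq\exp\Bigl(-N|I|\bigl[S(\hat\rho)+(\rho-L)_+-\hat\rho\ln(z_s/z)\bigr]\Bigr),
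\]
because $\ln(L/z_s)\geq1$.

Since the marginals of $B$ are $du$, we may distribute the integral of $S(\hat\rho)+P_0/2$ over the ends of the bonds. This gives
\[
\int_{\Lambda_0}S(\hat\rho)+\int_{\mathcal{B}}\tilde\rho(u)\tilde\rho(u')\,dB+P_0|\Lambda_0|
=\int_{\mathcal{B}}\Phi\bigl(\tilde\rho(u),\tilde\rho(u')\bigr)\,dB-\int_{\mathcal{B}'}\Bigl(S(\tilde\rho(u_{\rm out}))+\frac{P_0}2\Bigr)dB,
\]
where $\mathcal{B}'$ is the set of bonds in $\mathcal{B}$ with an end $u_{\rm out}$ outside $\Lambda_0$. By \eqref{eq:sym} and \eqref{eq:P0}, the last integral equals $-n_+n_-(\cut(\Lambda_+)+\cut(\Lambda_-))$. This produces the prefactors in \eqref{eq:W}. As $\Phi\geq0$ on $\mathcal{B}'$, we arrive at
\[
Y(\rho)\leq W^+_{s_+}(\Lambda_+)\,W^-_{s_-}(\Lambda_-)\exp\Bigl(N(P_0+C\eta^2+L|s|)|\Lambda_0|-N\En_{\Lambda_0}(\rho)\Bigr).
\]
It remains to multiply by $e^{N\En_{\Lambda_0}(\rho)/2}$ and to sum over $\rho$. For large $N$,
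\[
\sum_\rho e^{-N\En_{\Lambda_0}(\rho)/2}\leq\prod_{I\text{ in }\Lambda_0}\sum_{k\geq0}e^{-(k-NL|I|)_+/2}\leq(NL+4)^{|\mathcal{P}||\Lambda_0|}\leq e^{\eta^2N|\Lambda_0|}.\qedhere
\]
\end{proof}

We denote the Gibbs measure $\Theta\lambda_s/Z_M(s)$ on the torus by $\mu_s$ and its expectation by $\E_s$.

\begin{cor}\label{cor:pressure}
For $|s|\leq\eta$ we have
\[
P_M(s)\geq P_0+\max(sn_+,sn_-)-C\eta^2,\qquad P_M(0)\leq P_0+C\eta^2,\qquad \E_s\En_\T(\rho_\omega)\leq C\eta|\T| .
\]
\end{cor}

\begin{proof}
For the first bound, replace $f$ by $\bar f$ everywhere using Lemma \ref{lem:interp}. Then apply Jensen's inequality with respect to the Poisson process of intensity $N\rho^\pm$, under which the two species are independent. The second bound is Proposition \ref{prop:cut} with $\Lambda_0=\T$. The same proposition and the first bound give $\E_se^{N\En_\T/2}\leq e^{C\eta N|\T|}$, and the third bound follows from Jensen's inequality.
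\end{proof}

\section{Two nearly pure states on the torus}\label{sec:pure}

The function $P_M$ is smooth and strictly convex. By Corollary \ref{cor:pressure} and convexity, $P_M'(\eta)\geq n_+-C\eta$ and $P_M'(-\eta)\leq n_-+C\eta$. Since $8\zeta<n_+-n_-$, for small $\eta$ there are unique parameters $-\eta<s_-<s_+<\eta$, depending on $M$, with
\begin{equation}\label{eq:spm}
P_M'(s_-)=n_-+4\zeta,\qquad P_M'(s_+)=n_+-4\zeta .
\end{equation}
Our aim is to prove that $s_+-s_-\to0$ as $M\to\infty$. In this section and the next we fix $q\in\{+,-\}$, and we write $s=s_q$ and $\E=\E_{s_q}$.

\begin{lem}\label{lem:pure}
For every cube $Q$ we have $\E\int_Q|\rho_\omega-\rho^q|\leq C\zeta$.
\end{lem}

\begin{proof}
Let $q=+$. The inequality
\[
|\alpha-n_+|+|\beta-n_-|\leq2(n_+-\alpha)+\zeta+C_\zeta\Phi(\alpha,\beta)
\]
is strict at both zeros of $\Phi$. By compactness it holds on $[0,L]^2$ if $C_\zeta$ is large. We integrate it over all bonds and use \eqref{eq:spm} and Corollary \ref{cor:pressure}. This gives $\E\int_\T|\rho_\omega-\rho^+|\leq(9\zeta+C_\zeta\eta)|\T|$. The claim follows from translation invariance if $\eta$ is small. The case $q=-$ is the same, with $2(\alpha-n_-)$ on the right hand side.
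\end{proof}

Next we show that the particles of $\mu_s$ leave as much free space as those of an ideal gas of the same density. A \emph{site} is the set of all particles of one species located in one cube. For a union $U$ of sites let
\[
\psi_U(u)=\prod_{v\in\omega\cap U}\bigl(1-f(u,v)\bigr),\qquad \pi(u)=z_s(u)\prod_{v\in\omega}\bigl(1-f(u,v)\bigr).
\]
We use the Georgii--Nguyen--Zessin identity \cite{NZ}, which on the torus is immediate from the definition of $\mu_s$:
\begin{equation}\label{eq:gnz}
\E\sum_{v\in\omega}F(v,\omega\setminus v)=N\,\E\int F(v,\omega)\pi(v)\,dv .
\end{equation}

\begin{prop}\label{prop:vacancy}
For every cube $Q$ and every union $U$ of sites,
\begin{equation}\label{eq:vacancy}
\int_Q\bigl|\E\psi_U-e^{-J(\one_U\rho^q)}\bigr|\leq C\zeta,\qquad\int_Q|\E\pi-\rho^q|\leq C\zeta .
\end{equation}
Moreover, if $g$ is supported in $Q$ and $|g|\leq1$, then
\begin{equation}\label{eq:lln}
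\E\Bigl|\frac1N\sum_{u\in\omega}g(u)-\int g\rho^q\Bigr|^2\leq C\zeta .
\end{equation}
\end{prop}

\begin{proof}
Expanding the square and using \eqref{eq:gnz}, we find
\begin{equation}\label{eq:var}
\E\Bigl|\frac1N\sum_{u\in\omega}g(u)-\int g\pi\Bigr|^2=\frac1N\,\E\int g^2\pi+\E\langle g\pi,f(g\pi)\rangle\leq\frac CN .
\end{equation}
We apply this to the indicator functions of the atoms. For large $N$, Lemma \ref{lem:pure} then gives $\E\int_Q|\Pi(\pi-\rho^q)|\leq C\zeta$. Put $h=\one_U(\pi-\rho^q)$ and write
\[
Nf(\one_U\pi)-J(\one_U\rho^q)=(Nf-J)(\one_U\pi)+(J-\bar J)h+\Pi J\Pi h .
\]
The functions $\pi$ and $h$ are bounded by $L$. By Lemma \ref{lem:approx}, the first two terms therefore have norm at most $C\eta^2$ in $L^1(Q)$, for every $\omega$. The norm of the third is at most the integral of $|\Pi(\pi-\rho^q)|$ over the cubes near $Q$. Hence
\begin{equation}\label{eq:field}
\E\int_Q\bigl|Nf(\one_U\pi)-J(\one_U\rho^q)\bigr|\leq C\zeta .
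\end{equation}

Now let $k\in\{1,2\}$ and let $u_1,\dots,u_k$ be particles in $Q$. Put
\[
F(v)=1-\prod_i\bigl(1-f(u_i,v)\bigr),\qquad m=\sum_iJ(\one_U\rho^q)(u_i),\qquad\Psi_t=\prod_{v\in\omega\cap U}\bigl(1-tF(v)\bigr).
\]
By \eqref{eq:gnz} we have $\frac{d}{dt}\E\Psi_t=-\E\bigl[\Psi_t\,N\int_UF\pi\bigr]$. We integrate the derivative of $e^{m(t-1)}\E\Psi_t$ over $[0,1]$. Since $0\leq\Psi_t\leq1$ and $m\geq0$, this gives
\[
\Bigl|\E\prod_i\psi_U(u_i)-e^{-m}\Bigr|\leq\E\Bigl|N\int_UF\pi-m\Bigr| .
\]
For $k=1$ the first bound in \eqref{eq:vacancy} now follows from \eqref{eq:field}. The second is the case in which $U$ consists of all sites, because $ze^{-J\rho^q}=\rho^q$ and $|s|\leq\zeta$.

For $k=2$ we have $F=f(u_1,\cdot)+f(u_2,\cdot)-f(u_1,\cdot)f(u_2,\cdot)$. After integration over $u_1$ and $u_2$, the last term contributes at most $C/N$. Therefore
\[
\int_Q\int_Q\bigl|\E\,\pi(u_1)\pi(u_2)-\rho^q(u_1)\rho^q(u_2)\bigr|\,du_1\,du_2\leq C\zeta .
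\]
Together with \eqref{eq:vacancy} this shows that $\E|\int g(\pi-\rho^q)|^2\leq C\zeta$, and \eqref{eq:lln} follows from \eqref{eq:var}.
\end{proof}

\section{An upper bound on the partition function of an arbitrary region}\label{sec:region}

The estimates of Section \ref{sec:compare} determine the partition function of a region only up to an error proportional to its volume. This is not enough for a Peierls argument, because the volume enclosed by a contour can be arbitrarily large compared with the contour itself. In the following bound the volume term is exact.

\begin{prop}\label{prop:region}
For every region $\Lambda\subset\T$,
\[
\ln W^q_{s_q}(\Lambda)\leq NP_M(s_q)|\Lambda|+C\zeta N|\partial\Lambda| .
\]
\end{prop}

\begin{proof}
We write $W=W^q_{s_q}$ and note that $|\partial(\Lambda^c)|\leq C|\partial\Lambda|$.

\medskip\noindent\emph{Step A: Gluing.} We claim that
\begin{equation}\label{eq:glue}
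\ln Z_M(s)\geq\ln W(\Lambda)+\ln W(\Lambda^c)-C\eta^2N|\partial\Lambda| .
\end{equation}
By Lemma \ref{lem:interp} we may replace $f$ by $\bar f$ between $\Lambda$ and $\Lambda^c$. By \eqref{eq:soft} and \eqref{eq:sym}, the modified partition function equals $W(\Lambda)W(\Lambda^c)\,\E'e^{NX}$. Here $\E'$ refers to the product of the two probability measures defined by the integrands in \eqref{eq:W}, and
\[
X=L\int_{\partial\Lambda\cup\partial(\Lambda^c)}(\rho_\omega-\rho^q)_+-\int_{\mathcal{B}'}\bigl(\rho_\omega(u)\rho_\omega(u')-n_+n_-\bigr)\,dB,
\]
where $\mathcal{B}'$ is the set of bonds with exactly one end in $\Lambda$.

The integrands in \eqref{eq:W} do not increase when a particle is added, so $\bar\rho:=\E'\rho_\omega\leq z_s\leq L$. The values of $\rho_\omega$ at the two ends of a bond in $\mathcal{B}'$ are independent under $\E'$, and
\[
\bar\rho(u)\bar\rho(u')-n_+n_-\leq L(\bar\rho-\rho^q)_+(u)+L(\bar\rho-\rho^q)_+(u').
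\]
Since $(\bar\rho-\rho^q)_+\leq\E'(\rho_\omega-\rho^q)_+$, it follows that $\E'X\geq0$. Jensen's inequality gives \eqref{eq:glue}.

\medskip\noindent\emph{Step B: Reduction to a conditional entropy.} For a union $U$ of sites, let $H(U)=-\E\ln r_U$, where $r_U$ is the density of the law of $\omega\cap U$ with respect to $\lambda_s$. This is finite, because $1/Z_M(s)\leq r_U\leq1$ on admissible configurations. We identify a region with the union of its sites, so that $H(\T)=\ln Z_M(s)$. For disjoint $U$ and $U'$ let $H(U'|U)=H(U\cup U')-H(U)$.

We use two standard consequences of Jensen's inequality. First, $H(U'|U)$ does not increase when $U$ is enlarged. Secondly,
\begin{equation}\label{eq:gibbs}
H(U)\leq\ln\int F\,d\lambda_s-\E\ln F
\end{equation}
for every function $F\geq0$ of the configuration in $U$, and the same holds for conditional laws. Applying \eqref{eq:gibbs} to the integrand of $W(\Lambda^c)$ and using Lemma \ref{lem:pure}, we obtain
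\[
\ln W(\Lambda^c)\geq H(\Lambda^c)-Nn_+n_-\cut(\Lambda)-C\zeta N|\partial\Lambda| .
\]
Together with \eqref{eq:glue} this gives
\begin{equation}\label{eq:WH}
\ln W(\Lambda)\leq H(\Lambda|\Lambda^c)+Nn_+n_-\cut(\Lambda)+C\zeta N|\partial\Lambda| .
\end{equation}

\medskip\noindent\emph{Step C: The entropy of a single site.} Let $\xi$ be a site which does not belong to $U$, and put $g=\ln(\rho^q/z_s)+J(\one_U\rho^q)$, so that $|g|\leq C$. We condition on $\omega\cap U$ and apply \eqref{eq:gibbs} with $F=\prod_{u\in\omega\cap\xi}e^{g(u)}\psi_U(u)$. Almost surely $\psi_U(u)=1$ for all $u\in\omega\cap\xi$. Hence, by \eqref{eq:gnz} and \eqref{eq:vacancy},
\begin{align}
H(\xi|U)&\leq N\int_\xi\rho^q\,e^{J(\one_U\rho^q)}\,\E\psi_U-N\int_\xi g\,\E\pi\notag\\
&\leq-N\int_\xi\bigl(S(\rho^q)+\rho^qJ(\one_U\rho^q)\bigr)+C\zeta N .\label{eq:site}
\end{align}

\medskip\noindent\emph{Step D: The chain rule in a random order.} We order all sites of $\T$ uniformly at random. Let $U_\xi$ be the union of the sites which precede $\xi$, and let an overline denote the average over orders. By the chain rule,
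\[
H(\Lambda|\Lambda^c)=\sum_{Q\subset\Lambda}h_Q,\qquad h_Q=\sum_{\xi\text{ in }Q}\overline{H(\xi\,|\,U_\xi\cup\Lambda^c)},
\]
where $Q$ runs over cubes. For $Q\subset\Lambda\setminus\partial\Lambda$ we drop the conditioning on $\Lambda^c$. The chain rule for $H(\T)$ and translation invariance then give
\[
h_Q\leq\sum_{\xi\text{ in }Q}\overline{H(\xi|U_\xi)}=NP_M(s).
\]

For $Q\subset\partial\Lambda$ we use \eqref{eq:site}. Let $\xi$ be a site in $Q$, and let $\xi'$ be the site of the opposite species in a cube $Q'$. Then $\int_\xi\rho^qJ(\one_{\xi'}\rho^q)=n_+n_-B(Q,Q')$ by \eqref{eq:sym}. The site $\xi'$ belongs to $U_\xi\cup\Lambda^c$ with probability $1/2$ if $Q'\subset\Lambda$, and with probability one otherwise. Since $B(Q,\T)=1$, we obtain
\[
\frac{h_Q}{N}\leq-S(n_+)-S(n_-)-n_+n_-\bigl(1+B(Q,\Lambda^c)\bigr)+C\zeta=P_0-n_+n_-B(Q,\Lambda^c)+C\zeta .
\]
By Corollary \ref{cor:pressure} we have $P_0\leq P_M(s)+C\eta$. Summing over $Q$ yields
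\[
H(\Lambda|\Lambda^c)\leq NP_M(s)|\Lambda|-Nn_+n_-\cut(\Lambda)+C\zeta N|\partial\Lambda|,
\]
and the claim follows from \eqref{eq:WH}.
\end{proof}

\section{Existence of the first-order transition}\label{sec:peierls}

We now consider the state half way between the two parameters in \eqref{eq:spm}. Let
\[
s=\tfrac12(s_++s_-),\qquad h=\tfrac12(s_+-s_-)\in(0,\eta).
\]
By convexity of $P_M$,
\begin{equation}\label{eq:loss}
P_M(s_+)-hn_+\leq P_M(s)-4\zeta h,\qquad P_M(s_-)+hn_-\leq P_M(s)-4\zeta h .
\end{equation}
Thus at the parameter $s$ both phases fall short of the true pressure. We will show that contours cannot make up for this loss unless $h$ tends to zero.

\subsection{Contours and labels}

Phases and defects now refer to the profile $\rho_\omega$, and sets of cells are called connected with respect to adjacency. A \emph{contour} is a connected component of the set of defects. For each contour we fix a smallest cubical block of cells containing it, which we call its \emph{box}. The number of cells along a side of the box is the \emph{span} of the contour. A contour of span $k$ has at least $k$ cells. The following lemma allows us to ignore small contours. It is proved in Appendix \ref{app:labels}.

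\begin{lem}\label{lem:labels}
Let $1\leq k\leq M/\ell-3$, and let $\Gamma$ be the union of the contours of span at least $k$. Suppose that the boxes of the other contours do not cover $\T$. Then the cells outside $\Gamma$ can be given labels $\sigma\in\{+,-\}$ such that adjacent cells have equal labels, and such that the label of a cell equals its phase whenever the cell is adjacent to $\Gamma$ or lies outside all of those boxes.
\end{lem}

Let $\Gamma$ be any set of cells, and write $\#\Gamma$ for their number. Let $\sigma$ be a labelling of the remaining cells in which adjacent cells have equal labels, and let $j$ be an integer with $\ell/2<j\leq3\ell/4$. We define $\Lambda_0$ to be the union of the cubes at distance at most $j$ from a cube of $\Gamma$, where distances are taken between centres in the maximum norm. The other cubes form $\Lambda_+$ and $\Lambda_-$, according to the label of their cell.

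These regions satisfy the hypothesis of Proposition \ref{prop:cut}. The cubes of $\partial\Lambda_\pm$ have distance $j+1$ or $j+2$ from $\Gamma$. In particular they lie in cells adjacent to $\Gamma$, and
\begin{equation}\label{eq:sizes}
|\Lambda_0|\leq C\ell^d\,\#\Gamma,\qquad|\partial\Lambda_+|+|\partial\Lambda_-|\leq C\ell^{d-1}\#\Gamma .
\end{equation}
Put $\tau=3^{-d}c_0\zeta^{1-1/d}\ell^{d-1}$, and let $m_\pm$ be the number of colloids in $\Lambda_\pm$. We denote by $\mathcal{A}(\Gamma,\sigma,j)$ the event that
\begin{enumerate}
\item[(i)] $\En_{\Lambda_0}(\rho_\omega)\geq\tau\,\#\Gamma$,
\item[(ii)] $\Delta(\omega)\leq8\cdot3^d\zeta\ell^{d-1}\#\Gamma$,
\item[(iii)] $m_+-m_-\geq N\bigl(n_+|\Lambda_+|-n_-|\Lambda_-|-3\zeta|\T|\bigr)$.
\end{enumerate}

\begin{prop}[Peierls estimate]\label{prop:peierls}
If $\zeta$ and then $\eta$ are sufficiently small, then
\[
\mu_s\bigl(\mathcal{A}(\Gamma,\sigma,j)\bigr)\leq\exp\Bigl(-N\zeta h|\T|-\frac{N\tau}{4}\#\Gamma\Bigr).
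\]
\end{prop}

\begin{proof}
Let $\lambda$ be the measure in Proposition \ref{prop:cut}. Then $d\lambda_s=e^{-h(m_+-m_-)}d\lambda$. We bound this factor by (iii), use (i) and (ii) to insert the weight of Proposition \ref{prop:cut}, and then apply Proposition \ref{prop:region} and \eqref{eq:sizes}. This gives
\begin{align*}
\frac1N\ln\int_{\mathcal{A}}\Theta\,d\lambda_s\leq{}&\bigl(P_M(s_+)-hn_+\bigr)|\Lambda_+|+\bigl(P_M(s_-)+hn_-\bigr)|\Lambda_-|+(P_0+C\eta)|\Lambda_0|\\
&+3\zeta h|\T|-\Bigl(\frac\tau2-C\zeta\ell^{d-1}\Bigr)\#\Gamma .
\end{align*}
By Corollary \ref{cor:pressure} and $h<\eta$ we have $P_0\leq P_M(s)-4\zeta h+C\eta$. Using \eqref{eq:loss}, we see that the right hand side is at most
\[
\bigl(P_M(s)-\zeta h\bigr)|\T|-\Bigl(\frac\tau2-C\zeta\ell^{d-1}-C\eta\ell^d\Bigr)\#\Gamma .
\]
We choose $\zeta$ so small that $C\zeta\ell^{d-1}\leq\tau/8$. This condition does not involve $\ell$. We then fix $\ell$ by Lemma \ref{lem:defect} and take $\eta$ so small that $C\eta\ell^d\leq\tau/8$.
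\end{proof}

\subsection{The two activities coincide in the thermodynamic limit}

\begin{prop}\label{prop:h}
If $\varepsilon_0$ is sufficiently small, then $h\to0$ as $M\to\infty$.
\end{prop}

\begin{proof}
Let $m=(M/\ell)^d$ be the number of cells, and put $\nu_k=\zeta/(L2^kk^d)$. There are at most $C^n$ connected sets of $n$ cells which contain a given cell. We can therefore fix $\kappa$, depending on $\zeta$, such that for all $k\geq1$
\begin{equation}\label{eq:kappa}
e^{-\kappa k/2}<\kappa\nu_k,\qquad\sum_{\Gamma\in\mathcal{G}_k}e^{-\kappa\#\Gamma}\leq\exp\Bigl(m\sum_{n\geq k}(Ce^{-\kappa})^n\Bigr)\leq\exp\bigl(me^{-\kappa k/2}\bigr).
\end{equation}
Here $\mathcal{G}_k$ is the family of sets of cells all of whose components have at least $k$ cells. For given $\Gamma$ there are at most $2\cdot2^{3^d\#\Gamma}$ labellings. Hence, for $N$ large, Proposition \ref{prop:peierls} gives
\begin{equation}\label{eq:sumlabels}
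\sum_{\sigma,j}\mu_s\bigl(\mathcal{A}(\Gamma,\sigma,j)\bigr)\leq2\ell\exp\bigl(-N\zeta h|\T|-2\kappa\#\Gamma\bigr).
\end{equation}
All parameters, including $a$ and $b$, are now fixed.

Let $k_0\geq1$ be arbitrary and let $M/\ell\geq k_0+3$. We define $k(\omega)$ to be the smallest $k<k_0$ for which there are more than $\nu_km$ contours of span $k$. If there is no such $k$, we put $k(\omega)=k_0$. Let $\mathcal{T}$ be the event that $\int_\T(\rho_\omega-L)_+\leq\zeta|\T|$. By Corollary \ref{cor:pressure} and Markov's inequality, $\mu_s(\mathcal{T})\geq1/2$ if $\eta$ is small.

Suppose that $\omega\in\mathcal{T}$ and $k(\omega)=k$. The boxes of the contours of span less than $k$ cover at most $\sum_ii^d\nu_im\leq\zeta m/L<m$ cells. Let $\Gamma\in\mathcal{G}_k$ and $\sigma$ be given by Lemma \ref{lem:labels}. We claim that $\omega\in\mathcal{A}(\Gamma,\sigma,j)$ for some $j$.

Condition (i) follows from Lemma \ref{lem:defect}, since the sets $D''$ with $D\in\Gamma$ lie in $\Lambda_0$ and each point belongs to at most $3^d$ of them.

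For (ii), recall that every cell adjacent to $\Gamma$ has phase $\sigma$, and that each cube belongs to $\partial\Lambda_\pm$ for at most two values of $j$. The sum of $\Delta$ over the $\ell/4$ values of $j$ is therefore at most $2\cdot3^d\zeta\ell^d\,\#\Gamma$. Hence one of them satisfies (ii).

For (iii), we integrate $|\rho_\omega-n_\sigma|$ over the colloids outside $\Gamma$. The cells outside the boxes have phase $\sigma$ and contribute at most $\zeta|\T|$. In the boxes the integrand is at most $L+(\rho_\omega-L)_+$, so they contribute at most $2\zeta|\T|$. This proves the claim.

If $k<k_0$, then $\#\Gamma\geq\nu_km$. By \eqref{eq:kappa} and \eqref{eq:sumlabels},
\[
\mu_s\bigl(\mathcal{T}\cap\{k(\omega)=k\}\bigr)\leq2\ell\exp\bigl(m(e^{-\kappa k/2}-\kappa\nu_k)\bigr)\longrightarrow0\qquad\text{as }M\to\infty .
\]
Consequently, for all large $M$,
\[
\frac14\leq\mu_s\bigl(\mathcal{T}\cap\{k(\omega)=k_0\}\bigr)\leq2\ell\exp\bigl(m(e^{-\kappa k_0/2}-N\zeta\ell^dh)\bigr).
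\]
It follows that $\limsup_{M\to\infty}N\zeta\ell^dh\leq e^{-\kappa k_0/2}$. Since $k_0$ was arbitrary, $h\to0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

We may assume that $\delta$ is small, and we take $\zeta$ small compared with $\delta$. By Proposition \ref{prop:h} there is a sequence $M\to\infty$ along which $s_+$ and $s_-$ converge to a common limit $s_\star\in[-\eta,\eta]$. The convex functions $P_M$ converge to $P$ locally uniformly. By \eqref{eq:spm}, both $n_-+4\zeta$ and $n_+-4\zeta$ are therefore subgradients of $P$ at $s_\star$. This proves (a).

For (b), note that the law of the configuration in a fixed bounded region under $\mu_{s_\pm}$ has density at most one with respect to the finite measure $\lambda_1$. By weak-$*$ compactness in $L^\infty$ and a diagonal argument, a subsequence converges on all bounded measurable local functions. The limits are translation invariant. They are Gibbs measures at $s_\star$, because the finite-volume Gibbs kernels are local and depend continuously on $s$ in total variation, uniformly in the boundary condition.

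The bound \eqref{eq:lln} passes to the limit by truncation. By translation invariance it then holds for every $g$ as in the theorem. This class of functions and the densities $\rho^\pm$ are invariant under rotations. Averaging the two limits over $SO(d)$ thus gives invariant Gibbs measures $\mu^\pm$ which satisfy \eqref{eq:fluid}. They are distinct, as one sees by taking for $g$ the indicator function of the colloids in a ball of diameter one. \qed

\section{Conclusion}\label{sec:conclusion}

We proved that excluded volume alone separates an additive mixture of convex bodies into two dilute phases of different composition. The result holds for colloids of any convex shape, in every dimension $d\geq3$, and for every $z>e$. This is the whole coexistence range of the second virial functional. Indeed, minimising over the rod density leaves the function $S(\alpha)-s\alpha-ze^{-\alpha}$, which is strictly convex for $z\leq e$.

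Several questions remain open. We have not shown that $\mu^+$ and $\mu^-$ are extremal or that their correlations decay. In particular, \eqref{eq:fluid} shows that any positional or orientational order is small, and not that it vanishes exactly. We have also not determined the nature of the critical point. Finally, the proof requires the excluded volume of unlike particles to be much larger than that of like particles, so it does not apply to two species of spheres.

\appendix

\section{Approximation of the Mayer function}\label{app:approx}

\begin{proof}[Proof of Lemma \ref{lem:approx}]
All kernels vanish between cubes which are not near. We may therefore work in $\R^d$ and consider finitely many pairs of cubes. By \eqref{eq:thin}, both $a$ and $b/a$ tend to zero with $\varepsilon_0$.

A colloid $(x,R)$ overlaps a rod $(y,p)$ if and only if $x-y$ lies in the set
\[
G_{R,p}=[-\tfrac12,\tfrac12]p+b\mathbb{B}-aR\K .
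\]
The projection of $G_{R,p}$ onto $p^\perp$ lies within $O(a)$ of the origin. Its $(d-1)$-volume is $c_\K a^{d-1}(A(R,p)+o(1))$ for a constant $c_\K>0$, uniformly in $R$ and $p$. Every chord of $G_{R,p}$ in the direction $p$ has its ends at heights $\pm\frac12+O(a)$. Hence $1/N=c_\K a^{d-1}(1+o(1))$. Moreover, the Fourier transform $\varphi_{R,p}$ of $N\one_{G_{R,p}}$ satisfies
\[
|\varphi_{R,p}(k)|\leq C\min\bigl(1,|k\cdot p|^{-1}\bigr),\qquad
\varphi_{R,p}(k)\longrightarrow\varphi^0_{R,p}(k):=A(R,p)\,\frac{\sin(k\cdot p/2)}{k\cdot p/2},
\]
and the convergence is uniform in $R$, $p$ and bounded $k$.

Let $T$ and $T_0$ be the parts of $Nf$ and $J$ which map functions of rods to functions of colloids. By Plancherel's theorem and the Cauchy--Schwarz inequality, the $L^2$ operator norm satisfies
\[
\|T-T_0\|^2\leq\sup_k\int|\varphi_{R,p}(k)-\varphi^0_{R,p}(k)|^2\,dR\,dp .
\]
Since $\int\min(1,|k\cdot p|^{-2})\,dp\to0$ as $|k|\to\infty$, the right hand side tends to zero with $\varepsilon_0$.

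For the same reason, $T_0$ is the norm limit of its truncations to bounded frequencies. The function $A$ is a uniform limit of finite sums of products $A_1(R)A_2(p)$. Furthermore, a frequency cut-off followed by restriction to a cube $Q$ is a Hilbert--Schmidt operator on $L^2(\R^d)$. It follows that $\one_QT_0$ is compact. As the diameters of the atoms tend to zero, the orthogonal projections $\Pi$ converge strongly to the identity. Therefore $\|\one_Q(T_0-\Pi T_0\Pi)\|\to0$. We fix $\mathcal{P}$ so that the second term in the lemma is at most $\eta^2/3$.

The excluded volume of two colloids is at most $Ca^d$. The excluded set of two rods is the sum of a parallelogram and a ball of radius $2b$, so its volume is at most $Cb^{d-2}$. After multiplication by $N\leq Ca^{1-d}$, both are at most $C\varepsilon_0$ by \eqref{eq:thin}. This gives $N\int f(u,u')\,du'\leq2$. Together with $\|T-T_0\|\to0$, it also shows that the first term in the lemma tends to zero with $\varepsilon_0$. So does the third, because $|\bar J-N\bar f|\leq\bar J^2/(2N)$ and $\bar J$ is bounded for fixed $\mathcal{P}$.
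\end{proof}

\section{Removal of small contours}\label{app:labels}

\begin{proof}[Proof of Lemma \ref{lem:labels}]
Let $\phi=\pm1$ on cells of phase $\pm$ and $\phi=0$ on defects. We write $\nabla\phi$ for its increments along the oriented edges of the adjacency graph. For a contour $\gamma$, let $\theta_\gamma$ be equal to $\nabla\phi$ on edges with an end in $\gamma$ and to zero on all other edges. No edge meets two contours, and adjacent cells which are not defects have the same phase. Hence $\nabla\phi=\sum_\gamma\theta_\gamma$.

Three mutually adjacent cells meet at most one contour. On their three edges $\theta_\gamma$ therefore either equals $\nabla\phi$ or vanishes. In both cases its circulation around the triangle is zero.

Suppose that $\gamma$ has span less than $k$. We lift its box and the surrounding layer of cells to $\Z^d$ and extend $\theta_\gamma$ by zero. The cycles of the adjacency graph of $\Z^d$ are generated by triangles, so $\theta_\gamma=\nabla\phi_\gamma$ for some function $\phi_\gamma$. The complement of the box is connected, so we may assume that $\phi_\gamma$ vanishes there. We can then regard $\phi_\gamma$ as a function on the cells of the torus.

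The function $\phi_\gamma$ is constant on every connected set of cells which is disjoint from $\gamma$. A contour of span at least $k$, together with the cells adjacent to it, is such a set, and it is not contained in the box of $\gamma$. Hence $\phi_\gamma$ vanishes on it.

Now put $\sigma=\phi-\sum_\gamma\phi_\gamma$, where the sum runs over the contours of span less than $k$. Then $\nabla\sigma=0$ on all edges with no end in $\Gamma$. Moreover, $\sigma=\phi\in\{\pm1\}$ on those cells outside $\Gamma$ which are adjacent to $\Gamma$ or lie outside all the boxes. Every component of the complement of $\Gamma$ contains such a cell. Thus $\sigma$ takes only the values $\pm1$ outside $\Gamma$, and it has the required properties.
\end{proof}

\end{document}
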